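\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cA{{\mathcal A}}
\def\fm{{\mathfrak m}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}

\title{Clean models for local systems of any rank on arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wild ramification of a local system along a normal crossings divisor is clean if it is controlled by the refined Swan conductors at the generic points of the divisor. Kato proved that a local system of rank one on a surface becomes clean after finitely many blowups of points. Abbes and Saito expect clean models to exist in every rank. We prove Kato's theorem in every rank for arithmetic surfaces, with no restriction on the residue characteristic. The proof follows a hypothetical infinite sequence of non clean points along a valuation. It uses a single deformation of the cover which computes the conductors along the whole sequence.
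\end{abstract}

\maketitle

\section{Introduction}

Suppose that $X$ is a regular scheme, $D$ is a simple normal crossings divisor on $X$ and $\cF$ is an \'etale local system on $U=X\setminus D$. At a generic point of $D$, the wild ramification of $\cF$ is measured by rational numbers, the slopes, and by logarithmic differential forms, the refined Swan conductors (\cite{AS1}, \cite{AS2}, \cite{Sa}). The ramification is clean if these forms have no zeros and $\cF$ decomposes locally according to its slopes (Definition \ref{DefClean}). This is the hypothesis under which the logarithmic characteristic cycle is defined directly from the refined Swan conductors (\cite{Ka}, \cite{AS3}). It usually fails on a given $X$, so we would like to achieve it by blowing up. In rank one there is the following theorem.

\begin{Theorem}\label{Kato}(Kato, \cite[Theorem 4.1]{Ka})
Suppose that $X$ is excellent of dimension two and $\cF$ has rank one. Then $\cF$ becomes clean after finitely many blowups of closed points over $D$.
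\end{Theorem}

This theorem covers both algebraic and arithmetic surfaces. In the arithmetic case it is the starting point for the study of characteristic cycles and conductor formulas in rank one (\cite{Ka}, \cite{Oo}).

Abbes and Saito defined cleanliness in every rank on varieties over a perfect field. In the introduction of \cite{AS3} they state the expectation that clean models always exist. Kedlaya raised a similar problem for isocrystals on surfaces \cite[Section 4.4]{Ke1}. The analogue for connections on complex surfaces is the resolution of turning points of Kedlaya \cite{Ke2} and Mochizuki \cite{Mo}. In mixed characteristic we know of no earlier result beyond Theorem \ref{Kato}. Even the way in which the slopes vary under blowups of crossing points was posed as a question by Xiao \cite[Introduction]{X}.

In this paper we solve the problem for arithmetic surfaces.

\begin{Theorem}\label{Main}
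Let $k$ be an algebraically closed field of characteristic $p>0$. Suppose that $X$ is a regular scheme of dimension two, flat and of finite type over $W(k)$, and $D$ is a simple normal crossings divisor on $X$. Suppose that $\cF$ is a local system with finite monodromy on $X\setminus D$, of any rank, with coefficients in an algebraically closed field of characteristic $\ne p$.

Then $\cF$ is clean at all but finitely many points of $D$. If we blow up these points, replace $D$ by its reduced preimage and repeat, then after finitely many steps $\cF$ is clean at every point.
\end{Theorem}

This applies to regular models of curves over any complete discretely valued field of characteristic zero with residue field $k$. It has a global consequence.

\begin{Corollary}\label{Global}
Suppose that $X$ is a regular scheme of dimension two, flat and of finite type over $\ZZ[1/\ell]$, and $D$ is a simple normal crossings divisor on $X$. Then every locally constant constructible $\overline{\mathbb F}_\ell$-sheaf on $X\setminus D$ becomes clean after finitely many blowups of closed points over $D$.
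\end{Corollary}

There are two difficulties which do not occur in rank one. The first is that a refined Swan conductor is only defined over an extension of the residue field, so the orders of its coefficients can be fractions. Then a blowup can create a zero. For instance, the form $y^{1/p}\dlog x+dy$ has no zero, but after the substitution $y=xy_1$ its leading term is $x^{1/p}y_1^{1/p}\dlog x$. So we cannot argue by induction on the order of a zero.

The second difficulty is special to mixed characteristic. There is no self product of $X$ over a field. The conductors at a divisor are defined by deforming a regular presentation of the cover, and the deformation depends on the divisor. To compare infinitely many divisors we need one deformation which works for all of them. In Proposition \ref{Compare} we show that a deformation of any order of small index will do. This is related to Xiao's thickening spaces with error terms \cite{X}.

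As in \cite{Ke2}, we work along a valuation. If Theorem \ref{Main} fails, then there is an infinite sequence of quadratic transforms whose centers are not clean. In Section \ref{SecSeq} we exclude the valuations of rational rank two. In Section \ref{SecRank1} we show that the valuation has finite log discrepancy and a $p$-divisible value group. The normalized slope of each irreducible representation of the local monodromy group then decreases to a limit. The representations with positive limit are simultaneously clean infinitely often (Section \ref{SecPos}). Those with limit zero are clean from some stage on (Section \ref{SecZero}). Together these statements give a contradiction.

\section{Preliminaries}

\subsection{Some notation}
Let $W=W(k)$. We fix a complete algebraically closed valued field $(C,\val)$ containing $W$, with $\val(p)=1$ and value group $\RR$. We take it so large that all real valuations considered below are induced by embeddings into $C$. Its valuation ring is $\cO_C$, with maximal ideal $\fm$. Real valuations in mixed characteristic are normalized so that $p$ has value 1.

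A point of $D$ will mean a closed point $z\in D$ of the special fiber. Let $R$ be the henselization of $\cO_{X,z}$. We use regular parameters $x,y$ in $R$ such that $D$ is $x=0$ or $xy=0$. In the first case $z$ is \emph{free}, and in the second it is a \emph{crossing}. A branch of $D$ is vertical if $p$ vanishes on it, and horizontal otherwise. All of our data over henselian rings descend to \'etale neighborhoods of finite type, and we use this without comment.

\subsection{Slopes and cleanliness}
Suppose that $E:x=0$ is a vertical branch at $z$. Let $G^r$ denote the logarithmic ramification groups at $E$ (\cite{AS1}). For $r>0$ the group $G^r/G^{r+}$ is killed by $p$. A nontrivial character $\chi$ of it has a nonzero refined Swan conductor (\cite{Sa}), which we write as
\begin{equation}\label{eqrsw}
\rsw(\chi)=x^{-r}(a\dlog x+b\,dy).
\end{equation}
Here $a$ and $b$ are algebraic over the henselian discrete valuation ring $R/(x)$. Let $\ord$ be the unique extension of its valuation, with $\ord y=1$. Set
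$$
\ord_z\chi=\begin{cases}\min\{\ord a,\ord b\}&\text{if $z$ is free,}\\
\min\{\ord a,\ord b+1\}&\text{if $z$ is a crossing.}\end{cases}
$$
The map $\rsw$ is Galois equivariant, so conjugate characters have the same $\ord a$ and the same $\ord b$. Along a horizontal branch all slopes are zero.

\begin{Definition}\label{DefClean}
$\cF$ is clean at $z$ if its restriction to $\Spec R\setminus D$ has the following properties.
\begin{enumerate}
\item[1)] Its monodromy group has a normal $p$-Sylow subgroup.
\item[2)] It is a direct sum of local systems $\cF'$, each of which has a single slope along each branch of $D$.
\item[3)] Suppose that $\cF'$ has slope $r>0$ along a branch and $\chi$ is a character of $G^r/G^{r+}$ occurring in $\cF'$. If $z$ is free, then $\ord_z\chi=0$. If $z$ is a crossing, then $\ord_z\chi=-r'$, where $r'$ is the slope of $\cF'$ along the other branch.
\end{enumerate}
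\end{Definition}

Conditions 2) and 3) are the decomposition and nondegeneracy conditions of \cite{AS3}. That paper also imposes a boundedness condition, defined using $X\times_kX$, and shows that it follows from 1). In rank one, Definition \ref{DefClean} is Kato's definition, by \cite{KS}.

\subsection{Balls and lifted covers}
Let $\cP=W[x,y]^h$ be the henselization at $(p,x,y)$. The map $\cP\to R$ is surjective. Its kernel is generated by $\theta=p-\varpi$, where $\varpi\in(x,y)\cP$ is any lift of $p\in R$.

A \emph{$C$-point} is a $W$-homomorphism $P:R\to\cO_C$ which does not kill the equation of $D$. Write $v_P=\val\circ P$. A homomorphism $P':\cP\to\cO_C$ which is congruent to $P$ modulo $\fm$ is determined by
$$
\xi_1=x(P')/x(P)-1,\qquad \xi_2=y(P')-y(P).
$$
For $s>0$ and $c\ge0$, let $B(P,s,c)$ be the closed polydisc $\val\xi_1\ge s$, $\val\xi_2\ge s+c$. The \emph{ball} $B(P,s)$ is $B(P,s,0)$ if $z$ is free and $B(P,s,v_P(y))$ if $z$ is a crossing. The polydisc $B(P,s,v_P(y))$ is unchanged by an invertible monomial change of variables, since such a change is an automorphism of the formal torus.

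We write $P_t$ for a $C$-point whose valuation is monomial in $x,y$, with $v_P(y)=t$. If $E:x=0$ is vertical, then $P_0$ induces the valuation $v_E$ of $E$.

Suppose that $L$ is a Galois extension of degree $d$ of the quotient field of $R$. A \emph{lifted cover} for $L$ is a finite free $\cP$-algebra $\cS$ such that $\cS/\theta$ is an $R$-order in $L$ which is \'etale over $\Spec R[1/p]\setminus D$. We say that $\cS$ \emph{splits} over a polydisc if its pullback is a disjoint union of $d$ copies of the polydisc. Define
$$
s(P,c)=\inf\{s>0\mid \cS\text{ splits over }B(P,s,c)\}.
$$

Expand generators of $\cS$, and the inverse of its discriminant, in Taylor series $\sum c_m\xi^m$ at the $d$ points over $P$. Then $\cS$ splits over a polydisc if and only if all of these series converge on it. Thus
\begin{equation}\label{eqTaylor}
s(P,c)=\max\Big\{0,\ \limsup_{m=(m_1,m_2)}\frac{-w_P(m)-m_2c}{m_1+m_2}\Big\},
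\end{equation}
where $w_P(m)$ is the least value of the coefficients $c_m$. Using the characteristic polynomials of the $c_m$, we see that $w_P(m)$ is a finite minimum of numbers $v_P(g)/j$. Here the $j$ are positive integers and the $g$ are regular functions on $\Spec R[1/p]\setminus D$, all independent of $P$.

\subsection{Results which will be used}
Suppose that $E:x=0$ is vertical and $v=v_E$ has a unique extension to $L$. Let $r$ be the largest slope of $L$ at $E$, and set $r(v)=r\,v(x)$. Let $\cP_v$ be the henselization of $\cP$ at $(p,x)$, and let $\cO_{L,v}$ be the henselized valuation ring of $L$.

A \emph{presentation} is a finite flat local $\cP_v$-algebra $\cQ$ with $\cQ/\theta=\cO_{L,v}$, such that $\cQ$ is ind-\'etale over a polynomial ring $W[x',y']$, its maximal ideal is $(p,x')$, and $x$ is a unit times a power of $x'$. Presentations exist \cite[Lemma 1.1]{Sa}.

\begin{Theorem}\label{ThmAS}(Abbes and Saito \cite[Section 5]{AS2}, Saito \cite[Section 1 and Theorem 2]{Sa})
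Suppose that $\cQ$ is a presentation and $v_P=v$. Then $\cQ$ splits over $B(P,s)$ for $s>r(v)$. If $r>0$ and $\chi_1,\ldots,\chi_n$ is a basis of the characters of ${\rm Gal}(L)^r$, then over $B(P,r(v))$ the cover $\cQ$ is a disjoint union of copies of
\begin{equation}\label{eqAS}
T_l^p-T_l=x(P)^{-r}(a_l\xi_1+b_l\xi_2),\qquad 1\le l\le n.
\end{equation}
Here $a_l,b_l\in\cO_C$ lift the coefficients of $\rsw(\chi_l)$ in (\ref{eqrsw}).
\end{Theorem}

We will say that a lifted cover $\cS$ is \emph{exact at $v$} if the conclusions of Theorem \ref{ThmAS} hold for $\cS$ in place of $\cQ$.

\begin{Theorem}\label{ThmXiao}(Xiao \cite{X})
The Swan conductor of a complex Galois representation with finite image of a complete discretely valued field of mixed characteristic is in $\frac12\ZZ$. In particular, the slopes of a Galois extension of degree $d$ are in $\frac1{2d}\ZZ$.
\end{Theorem}

In a definable family over an algebraically closed valued field, the number of connected components of the Berkovich fiber is a definable function of the parameter. This follows from the uniform version of the main theorem of Hrushovski and Loeser \cite[Section 11.7 and Chapter 14]{HL}. A cover of degree $d$ of a polydisc splits exactly when it has $d$ components. Elimination of quantifiers now gives the following statement.

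\begin{Theorem}\label{ThmHL}
Suppose that $\cS$ is a lifted cover. Consider those polydiscs
$$
\val\xi_1\ge s_1,\quad \val(\xi_2-H\xi_1)\ge s_2\qquad(H\in C)
$$
about $C$-points $P$ which lie in the open unit polydisc. There are finitely many $g_j\in R[H]$ such that the splitting of $\cS$ over such a polydisc is decided by a fixed Boolean combination of homogeneous $\QQ$-linear inequalities in $s_1$, $s_2$ and the $\val g_j(P,H)$. The same holds for the discs $\xi_1=0$, $\val\xi_2\ge s_2$, and for covers of $k[x,y]^h$.
\end{Theorem}

We also use two standard forms of Hensel's lemma (see \cite{El} and \cite[Section 3.4]{Be}).

(H1) Suppose that $A$ is the ring of integral functions on a closed polydisc, and $\cS$ is a finite free complete intersection over $A$. Suppose that its discriminant is a unit times a constant $\Delta$, and $\lambda$ is a constant with $\val\lambda>2\val\Delta$. Then the $A$-points of $\cS$ are in bijection with the classes modulo $\lambda/\Delta$ of its $A/\lambda$-points. In particular, a complete intersection over $\cP$ or $\cP_v$ with discriminant $\Delta$ splits over $B(P,s)$ if $s>2v_P(\Delta)$.

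(H2) Suppose that $v$ is a point of a Berkovich curve $Y$. Consider two finite \'etale covers of a neighborhood in $Y\times{\mathbb A}^n$ of the closed unit polydisc over $v$. An isomorphism between them over the geometric fiber of this polydisc is defined over a finite separable extension of the completed residue field of $v$. On the corresponding \'etale neighborhood of $v$, it extends to the product of a neighborhood of $v$ and a polydisc of radius larger than 1.

\section{Some calculations with lifted covers}

In this section $E:x=0$ is a vertical branch at $z$, and $v=v_E$ has a unique extension to $L$. The first lemma reads off the zeros of the refined Swan conductors. A formula of this kind for the geometric Swan conductor on a rigid disc is proven by Bah \cite{Ba}.

\begin{Lemma}\label{Slope}
Suppose that $\cS$ is exact at $v$. If $r>0$, then for all small $t,c\ge0$,
$$
s(P_t,c)=r\,v_{P_t}(x)-\min_l\min\{t\ord a_l,\ t\ord b_l+c\},
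$$
where zero coefficients are omitted. If $r=0$, then $s(P_t,c)\to0$ as $t\to0$.
\end{Lemma}

\begin{proof}
The points $P_t$ converge to $v$ in the Berkovich curve of $X$. Suppose that $r>0$. Lift $x^{-r}$ and the $a_l,b_l$ to functions on an \'etale neighborhood of $v$, lifting zero to zero. For small $t$, the lifts of $a_l$ and $b_l$ have values $t\ord a_l$ and $t\ord b_l$ at $P_t$.

By (H2) there is $\gamma>0$ such that, for small $t$, the cover $\cS$ is a union of copies of (\ref{eqAS}) over $B(P_t,r(v)-\gamma,0)$. If $f$ is a linear form, then $T^p-T=f$ splits over a closed polydisc about $0$ if and only if $f$ has positive value everywhere on it. This gives the formula.

If $r=0$, apply (H2) to the splitting over $B(P_0,s)$ for each rational $s>0$.
\end{proof}

\begin{Proposition}\label{Compare}
Suppose that $p$ is a unit times $x^e$ in $R$. Suppose that $\cS$ is a lifted cover such that $x^c\cO_{L,v}\subset(\cS\otimes\cP_v)/\theta$, where $2c+1<e$. Then $\cS$ is exact at $v$.
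\end{Proposition}

\begin{proof}
Let $\cQ$ be a presentation. Fix $P$ with $v_P=v$, a positive rational number $s\ge r(v)$, and $\lambda\in C$ of value $s$. Let $A=\cO_C\langle\xi_1/\lambda,\xi_2/\lambda\rangle$, which is a $\cP_v$-algebra, and let $\cS_A=\cS\otimes A$. We will show that $\cS_A[1/p]\cong(\cQ\otimes A)[1/p]$. We may take $\varpi$ to be a unit times $x^e$. Since $\varpi(P)=p$, we then have that $\theta\in p\lambda A$.

Choose a basis $f_1=1,f_2,\ldots,f_d$ of $\cO_{L,v}$ over $\cP_v/\theta$. Lift $x^cf_l$ to $\cS\otimes\cP_v$ and divide by $x^c$, obtaining elements $\tilde f_l\in\cS_A[1/p]$ with $\tilde f_1=1$. Let $\cA$ be their $A$-span. Then $\cS_A\subset\cA+\theta x^{-c}\cS_A$, so $\cS_A\subset\cA$ by Nakayama's lemma.

Lift the structure constants of the $f_l$ to $\cP_v$. The $\tilde f_l$ satisfy the lifted multiplication table modulo $\theta x^{-2c}\cS_A$. Thus $\cA$ is a finite $A$-algebra with $\cA[1/p]=\cS_A[1/p]$, and we have a homomorphism of $\cP_v$-algebras
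$$
\cQ\to\cO_{L,v}\to\cA/J,\qquad J=\theta x^{-2c}\cA\subset\fm\lambda x\cA.
$$
Since $\cQ$ is ind-\'etale over $W[x',y']$ and $\cA$ is henselian along $J$, this lifts to a $W$-homomorphism $g:\cQ\to\cA$. We have that
$$
g(x)=x(P)(1+\xi_1'),\quad g(y)=y(P)+\xi_2',\quad\text{with }\xi_j'/\lambda\equiv\xi_j/\lambda\bmod\fm\cA.
$$
Sending $\xi_j$ to $\xi_j'$, we extend $g$ to a homomorphism $\cQ\otimes A\to\cA$ which is $A$-linear modulo $\fm$.

Let $\cA'$ and $\cA^\circ$ be the integral closures of $A$ in $(\cQ\otimes A)[1/p]$ and in $\cS_A[1/p]$. Then $g$ maps $\cA'$ to $\cA^\circ$. By Theorem \ref{ThmAS}, $\cA'$ is finite \'etale over $A$. The ring $\cA^\circ$ is henselian along $\fm\cA^\circ$. Thus $g$ is congruent modulo $\fm$ to an $A$-algebra homomorphism $g':\cA'\to\cA^\circ$.

At $\xi=0$ we have that $\theta=0$, so $g$ induces the identity of $L\otimes C$ there. So does $g'$, because $\cA'$ is \'etale. Hence $g'$ defines a finite flat morphism of covers of $B(P,s)$ which has degree one over $\xi=0$. This fiber meets every component, so the morphism is an isomorphism.
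\end{proof}

\section{Sequences of quadratic transforms}\label{SecSeq}

Suppose that $z_0,z_1,\ldots$ is an infinite sequence of points, where $z_{i+1}$ is on the exceptional divisor of the blowup of $z_i$. Let $R_0\to R_1\to\cdots$ be their henselian local rings, with regular parameters $x_i,y_i$, and let $\cP_i=W[x_i,y_i]^h$.

By \cite[Lemma 12]{Ab}, $\cup R_i$ is the ring of a strictly henselian valuation $\nu$ on a field $K$. Let $L/K$ be the extension cut out by $\cF$ and let $G$ be its Galois group. Then $G$ has a normal $p$-Sylow subgroup $G_p$, with abelian quotient. For large $i$, $G$ is the monodromy group of $\cF$ at $z_i$. We will freely drop finitely many terms of the sequence, and regard a finite extension of $K$ as defined over the $R_i$.

Suppose that every vertical branch at $z_i$ has only one prime over it in $L$. Then its wild ramification groups are normal subgroups of $G$ contained in $G_p$. So an irreducible representation of $G$ has a single slope $r$ along the branch, and the characters of $G^r/G^{r+}$ occurring in it are conjugate.

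Decompose $\cF$ according to the $G$-orbits of the irreducible representations of $G_p$. These representations lift to characteristic zero. Thus $\cF$ is clean at $z_i$ if condition 3) of Definition \ref{DefClean} holds for all irreducible complex representations $\tau$ of $G$ which are nontrivial on $G_p$. From now on $\tau$ is such a representation and $L_\tau$ is the extension which it cuts out. In Lemma \ref{Slope} for $L_\tau$ we can take the $\chi_l$ to occur in $\tau$, and then the minimum over $l$ can be omitted.

\begin{Proposition}\label{CaseFree}
If all of the $z_i$ are free, then $\cF$ is clean at $z_i$ for $i\gg0$.
\end{Proposition}

\begin{proof}
The $z_i$ follow a nonsingular formal curve which is transversal to $D$. This curve is a branch of the special fiber or is finite over $W$. In either case it is defined over $R_0$. So we may assume that $x_i=x$ and $y_i=y/x^i$. The field $K$ is henselian for the $y$-adic valuation, and $L$ is unramified for this valuation.

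Let $M$ be $L$ or $L_\tau$. Then $M$ is determined by a totally ramified extension of $R_0/(y)$. Let $x'$ be a uniformizer of this extension. Lift the expression of $x$ as a unit times a power of $x'$ to a finite free homomorphism $W[x]^h\to W[x']^h$. Its discriminant is nonzero modulo $y$, so it is a unit times a fixed power $x^c$ in $R_i$ for $i\gg0$.

For these $i$, the ring $\cS=W[x',y_i]^h$ is a lifted cover for $M$. There is one prime over $x=0$, and $\cS$ localizes to a presentation there. So $\cS$ is exact at $x=0$.

Renumber so that this holds for all $i\ge 0$. The splitting of $\cS$ only involves $\xi_1$, so $s(P,0)$ does not depend on $i$. On monomial valuations, $s(P,0)/v_P(x)$ is a piecewise linear function of $v_P(y)/v_P(x)$ with finitely many pieces, by Theorem \ref{ThmHL}. It lies between $0$ and $2c$ by (H1), so it is eventually constant. By Lemma \ref{Slope}, $\ord_{z_i}\chi=0$ for $i\gg0$.
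\end{proof}

\begin{Lemma}\label{Toric}
Suppose that all of the $z_i$ are crossings and $M/K$ is finite Galois. Then for $i\gg0$, each branch at $z_i$ has one prime over it in $M$. Further, there is a lifted cover for $M$ over $\cP_i$ which is exact at every vertical divisorial valuation which is monomial in $x_i,y_i$. This includes the vertical branches at $z_i$.
\end{Lemma}

\begin{proof}
The values $\nu(x_0)$ and $\nu(y_0)$ are rationally independent, and we may take $x_i,y_i$ to be Laurent monomials in $x_0,y_0$. Apply resolution of singularities \cite{Li} to the normalization of $R_0$ in $M$. We obtain a henselian regular local ring $S$, dominated by $\nu$, with regular parameters $x',y'$ such that $x_0$ and $y_0$ are units times monomials in $x',y'$. The matrix of exponents is nonsingular.

Lifting the units gives a homomorphism $\cP_0\to W[x',y']^h$. The image of $\theta$ is congruent to $p$ modulo $(x',y')$, so it generates the kernel of $W[x',y']^h\to S$.

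Now $x_i$ and $y_i$ are units times Laurent monomials in $x',y'$. Let $\Gamma_i$ be the monoid of lattice points in the cone spanned by their exponents. It contains the exponents of $x'$ and $y'$ for $i\gg0$, since $x'$ and $y'$ have positive value. Set $\cS=W[\Gamma_i]^h$. This ring is Cohen--Macaulay and finite over $\cP_i$, hence free. The quotient $\cS/\theta$ is a henselian local ring of a toric modification of $S$. It is normal, so it is the normalization of $R_i$ in $M$. Its two toric divisors are the only primes over the two branches.

Suppose that $v$ is a vertical monomial divisorial valuation. Extract the corresponding ray by toric blowups of $\cP_i$ and of $\cS$. Henselize at the generic points of the special fibers of the two resulting divisors. This gives a presentation $\cP_v\to\cQ$, and $\cQ$ agrees with $\cS\otimes\cP_v$ away from the divisor. So $\cS$ is exact at $v$.
\end{proof}

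\begin{Proposition}\label{CaseCross}
If all of the $z_i$ are crossings, then $\cF$ is clean at $z_i$ for $i\gg0$.
\end{Proposition}

\begin{proof}
Lemma \ref{Toric} for $L$ gives the uniqueness of the primes. Let $\cS$ be the cover of Lemma \ref{Toric} for $L_\tau$. By Theorem \ref{ThmHL}, $s(P,v_P(y))$ is piecewise linear on the open cone of monomial valuations, with finitely many rational breaks. So for $i\gg0$ it has the form
$$
\lambda v_P(x_i)+\mu v_P(y_i)
$$
on the valuations which are monomial in $x_i,y_i$ and centered at $z_i$.

If $x_i=0$ is vertical with slope $r$, then Lemma \ref{Slope} shows that $\lambda=r$, and that $\mu=-\ord_{z_i}\chi$ when $r>0$. The same holds with the two branches exchanged. So it only remains to show that $\mu=0$ if $y_i=0$ is horizontal.

In that case $v_P(y_i)$ is unbounded on the cone. On the other hand, in mixed characteristic the value of the discriminant of a Galois extension of discretely valued fields is bounded in terms of $p$ and the degree. This is seen by reducing to a tower of Kummer extensions of prime degree. So the numbers $r(v)$ are bounded, by (H1). Since $\cS$ is exact at the divisorial points of the cone, $\mu=0$.
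\end{proof}

\begin{Corollary}\label{Integral}
In Lemma \ref{Slope}, suppose that $r>0$. Then for small $t$ we have that $s(P_t,t)=\lambda v_{P_t}(x)+\mu v_{P_t}(y)$ with $\lambda,\mu\in\frac1{2d}\ZZ$.
\end{Corollary}

\begin{proof}
Apply Lemma \ref{Toric} to the sequence of points over $z$ on the strict transforms of $E$. We get a second lifted cover, which is exact at $v_E$ and at all nearby monomial divisorial valuations $v$. By Lemma \ref{Slope}, the two covers have the same function $s(P_t,t)$ for small $t$. So this linear function equals $r(v)$ at these $v$. By Theorem \ref{ThmXiao}, $\lambda\alpha+\mu\beta\in\frac1{2d}\ZZ$ for all coprime pairs $(\alpha,\beta)$ in an open cone. These pairs generate $\ZZ^2$.
\end{proof}

\section{Nondiscrete valuations of rational rank 1}\label{SecRank1}

In this section and the next two, we suppose that the sequence contains infinitely many free points and infinitely many crossings. We renumber so that $z_0,z_1,\ldots$ are the successive \emph{free} points.

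We may choose parameters with $t_i=\nu(y_i)\le\nu(x_i)$, replacing $y_i$ by $y_i-x_i$ if necessary. The sequence of quadratic transforms $R_i\to R_{i+1}$ is then given by
\begin{equation}\label{eqStep}
x_i=x_{i+1}^{m_i}u^{a'},\qquad y_i=x_{i+1}^{q_i}u^{b'},\qquad m_ib'-q_ia'=1,\quad m_i\ge q_i\ge1.
\end{equation}
Here $u=y_i^{m_i}/x_i^{q_i}$ is $\alpha+y_{i+1}$ or $\alpha+y_{i+1}+x_{i+1}$, with $\alpha\in W^\times$. Infinitely many $m_i$ are larger than 1. The same formulas define homomorphisms $\cP_i\to\cP_{i+1}$, and $\theta$ generates the kernel of each $\cP_i\to R_i$.

For $0\ne g\in R_i[1/x_i]$, remove the largest possible power of $x_i$ from $g$, and let $\ord_ig$ be the order of the residue in $R_i/(x_i)$. The initial form of $g$ for the weights $m_i,q_i$ has degree at most $\ord_ig$ in $y_i$. This degree is at least $m_i\ord_{i+1}g$. Thus
\begin{equation}\label{eqOrd}
\ord_{i+1}g\le(\ord_ig)/m_i.
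\end{equation}
So every nonzero element of $K$ is a unit times a power of $x_i$ in $R_i[1/x_i]$ for $i\gg0$. We assume that this holds for $p$ in $R_0$. The value group $\nu K=\cup\ZZ\nu(x_i)$ is a dense subgroup of $\QQ$.

Let $v_i$ be the valuation of the divisor $x_i=0$, and let $T_i$ be the set of $C$-points of $R_i$ which are local homomorphisms. We have that $v_P(x_i)=v_i(x_i)=\nu(x_i)$ for $P\in T_i$. The following two lemmas are proven in the appendix.

\begin{Lemma}\label{Unique}
Suppose that $M/K$ is finite Galois. Then for $i\gg0$, $v_i$ has a unique extension to $M$, and its inertia group is ${\rm Gal}(M/K)$.
\end{Lemma}

\begin{Lemma}\label{Order}
Suppose that $M/K$ is finite Galois, with valuation ring $\cO_M$, and $\epsilon>0$. Then there is an order $\cO_\nu[w_1,\ldots,w_n]$ in $\cO_M$ which contains $b\cO_M$ for some $b\in K$ with $\nu(b)<\epsilon$. It is defined by $n$ equations, of which the $j$-th is a monic polynomial in $w_j$ over $\cO_\nu[w_1,\ldots,w_{j-1}]$.
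\end{Lemma}

Fix $\tau$ and let $d=[L_\tau:K]$. Apply Lemma \ref{Order} to $L_\tau$ with $\epsilon=1/(6d)$. After renumbering, the equations have coefficients in $R_0$, and the discriminant $\Delta$ of the order is a unit times a power of $x_0$. Lift the equations to $\cP_0$. This gives a lifted cover $\cS$, which we pull back to all of the $\cP_i$.

The normalization $S_i$ of $R_i$ in $L_\tau$ is free over $R_i$. The determinant of the inclusion $\cS\otimes R_i\subset S_i$ is a unit times a power $x_i^{c_i}$, and
\begin{equation}\label{eqDisc}
\nu(\Delta)=2c_i\nu(x_i)+\nu({\rm disc}\,S_i),\qquad 2c_i\nu(x_i)\le2d\,\nu(b)<\tfrac13 .
\end{equation}
Since $\nu(x_i)\to0$, Proposition \ref{Compare} shows that \emph{$\cS$ is exact at $v_i$ for all large $i$}. We assume that this and Lemma \ref{Unique} for $L$ hold for all $i$.

Let $s_i(P,c)$ be the function $s(P,c)$ for $\cS$ over $\cP_i$, and write $s_i(P)=s_i(P,0)$. Set $r_i=r(v_i)$, which is positive. With $a,b$ as in (\ref{eqrsw}) for a character occurring in $\tau$, set
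$$
n_i=\min\{\ord a,\ord b\},\qquad o_i=\min\{\ord a,\ord b+1\}.
$$
Then $\tau$ is clean at $z_i$ if and only if $n_i=0$. Let $P_t$ be monomial in $x_i,y_i$. By Lemma \ref{Slope},
\begin{equation}\label{eqCrit}
s_i(P_t)=r_i-n_it\quad\text{for small }t.
\end{equation}
If $P\in T_i$, $v_P(y_i)\ge t$ and $g\in R_i[1/x_i]$, then $v_P(g)\ge v_{P_t}(g)\ge v_i(g)$. So (\ref{eqTaylor}) gives
\begin{equation}\label{eqMax}
s_i(P)\le s_i(P_t)\le r_i.
\end{equation}
In particular, $n_i\ge0$.

\begin{Proposition}\label{Ineq}
We have that $o_i\in\frac1{2d}\ZZ$ and
$$
m_in_{i+1}t_i\le r_i-r_{i+1}\le o_it_i.
$$
If $n_{i+1}>0$, then $r_i-r_{i+1}\ge t_i/(2d)$.
\end{Proposition}

\begin{proof}
Set $\sigma(t)=s_i(P_t,t)$ for $0\le t\le t_i$. This function is convex by (\ref{eqTaylor}), and $\sigma(0)=r_i$. Its right derivative at 0 is $-o_i$ by Lemma \ref{Slope}, and $o_i\in\frac1{2d}\ZZ$ by Corollary \ref{Integral}.

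By (\ref{eqStep}), if $P\in T_{i+1}$ or $v_P=v_{i+1}$, then the polydisc $B(P,s,t_i)$ for $\cP_i$ is the ball $B(P,s)$ for $\cP_{i+1}$. So $\sigma(t_i)=r_{i+1}$, and the upper bound follows from convexity.

For $t$ slightly larger than $t_i$, redefine $P_t$ to be monomial in $x_{i+1},y_{i+1}$, with $v_{P_t}(y_{i+1})=m_i(t-t_i)$. The calculation before (\ref{eqOrd}) shows that $v_{P_t}(g)$ is still concave across $t_i$ for every $g\in R_i[1/x_i]$. Thus $s_i(P_t,t_i)$ is convex in $t$. By (\ref{eqCrit}) for $i+1$, its right derivative at $t_i$ is $-m_in_{i+1}$. So for $t\le t_i$,
$$
\sigma(t)\ge s_i(P_t,t_i)\ge r_{i+1}+m_in_{i+1}(t_i-t).
$$
Taking $t=0$ gives the lower bound.

If $n_{i+1}>0$, this also shows that the left derivative of $\sigma$ at $t_i$ is negative. The $P_t$ with $t$ slightly less than $t_i$ are centered at a crossing on the divisor of $v_{i+1}$. The parameters there are Laurent monomials in $x_i,y_i$. By Corollary \ref{Integral} at this crossing, the left derivative is in $\frac1{2d}\ZZ$. By convexity, all slopes of $\sigma$ are at most $-1/(2d)$.
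\end{proof}

\begin{Corollary}\label{Finite}
If $\cF$ is not clean at any $z_i$, then $\sum t_i<\infty$.
\end{Corollary}

\begin{proof}
The positive number $\sum_\tau r_i(\tau)$ drops by at least $t_i/(2|G|)$ at each step.
\end{proof}

\begin{Proposition}\label{Tame}
Suppose that $p\nmid m_i$ for $i\gg0$. Then $n_i=0$ for $i\gg0$.
\end{Proposition}

\begin{proof}
We may assume that $p\nmid m_i$ for all $i$. Set $\epsilon_i=t_0+\cdots+t_{i-1}$. Consider the curve $x_0=x_0(P)$ in a ball $B(P,s)$ for $\cP_i$, and write $\delta g=g-g(P)$ on it.

For $j\le i$, $x_0$ is a unit times a power of $x_j$ with exponent prime to $p$. So $y_i$ is a coordinate on the curve, and $\val(\delta x_j/x_j)\ge\val\delta y_j$. From $u=y_j^{m_j}/x_j^{q_j}$ we get $\val\delta y_{j+1}=\val\delta y_j-t_j$ for $j<i$. Thus in the coordinates of $\cP_0$, the curve is the disc $\xi_1=0$, $\val\xi_2\ge s+\epsilon_i$.

Let $\lambda$ be the infimum of the $s>0$ such that $\cS$ splits over the disc $\xi_1=0$, $\val\xi_2\ge s$ about $P$. By Theorem \ref{ThmHL}, there is $j$ such that $\lambda$ is independent of $P\in T_j$. For $i>j$, set $\lambda_i=\lambda-\epsilon_i$. Then $\lambda_i\le s_i(P)\le r_i$ on $T_i$. There are two cases.

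If $r_i=\lambda_i$, then $n_i=0$ by (\ref{eqCrit}), and so $o_i\le1$.

If $r_i>\lambda_i$, then the cover (\ref{eqAS}) at $v_i$ splits over our curve. So $\rsw(\chi)$ is a multiple of $\dlog x_0$, in which $\dlog x_i$ has a unit coefficient. Hence $o_i=n_i$.

By Proposition \ref{Ineq}, $n_{i+1}\le1$ in the first case and $n_{i+1}\le n_i/m_i$ in the second. Thus $o_i\le1$ for all large $i$. For these $i$ the difference $r_i-\lambda_i$ is nondecreasing. So one of the two cases holds for all large $i$. In the second case, the numbers $n_i\in\frac1{2d}\ZZ$ tend to zero.
\end{proof}

\section{Slopes with a positive limit}\label{SecPos}

In this section we suppose that $\epsilon=\sum t_i$ is finite. We renumber so that $\epsilon<\lim r_i(\tau)$ for every $\tau$ for which this limit is positive.

Let $\Omega_i$ be the free $R_i$-module with basis $\dlog x_i,dy_i$, obtained from the logarithmic differentials of $\cP_i$ over $W$. By (\ref{eqStep}), $\Omega_{i+1}$ has the basis $\dlog x_i,dy_i/y_i$. Also $(x_i,y_i)R_{i+1}=y_iR_{i+1}$. The two kinds of steps in the next lemma are analogous to the two types of Artin--Schreier extensions which are followed along such sequences in \cite{C}.

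\begin{Lemma}\label{Frames}
There are bases $\eta_i,\zeta_i$ of $\Omega_i$, elements $H_i\in R_i[1/x_i]$, and units $\kappa_i,\varrho_i$ of $R_i[1/x_i]$, such that
$$
\dlog x_0=\kappa_i\eta_i,\qquad dy_0-H_i\dlog x_0=\kappa_i\varrho_i\zeta_i,
$$
$$
H_{i+1}\in H_i+\varrho_iR_i,\qquad \varrho_{i+1}=\varrho_iy_i^{\pm1}.
$$
\end{Lemma}

\begin{proof}
Start with $\kappa_0=\varrho_0=1$ and $H_0=0$. Suppose that the coefficient of $\dlog x_i$ in $\eta_i$ is a unit. Then there is $g\in R_i$ such that $\zeta_i-g\eta_i$ is a unit times $dy_i$. Take
$$
\eta_{i+1}=\eta_i,\quad\zeta_{i+1}=(\zeta_i-g\eta_i)/y_i,\quad H_{i+1}=H_i+g\varrho_i,\quad\varrho_{i+1}=\varrho_iy_i.
$$
Otherwise this coefficient is divisible by $y_i$ in $R_{i+1}$. Take $\eta_{i+1}=\eta_i/y_i$, $\zeta_{i+1}=\zeta_i$, $H_{i+1}=H_i$ and $\varrho_{i+1}=\varrho_i/y_i$.
\end{proof}

The numbers $\rho_i=\nu(\varrho_i)$ converge to a real number $\rho$, since $\epsilon$ is finite.

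Let $M/K$ be finite Galois and let $\phi\in M$. We take $i$ so large that $\phi$ is integral over $R_i[1/x_i]$ and Lemma \ref{Unique} holds for $M$. We will say that $\phi$ is \emph{near} at $i$ if $v_i(\phi-H_i)\ge\rho_i$. Define
$$
\ell_i(\phi)=\begin{cases}0&\text{if $\phi$ is near at $i$,}\\ \ord_i\Nm_{M/K}(\phi-H_i)&\text{otherwise.}\end{cases}
$$
Since $v_i$ has a unique extension, $\ell_i(\phi)=\ell_i(\phi')$ whenever
\begin{equation}\label{eqSame}
v_i(\phi-\phi')\ge\rho_i\quad\text{or}\quad v_i(\phi-\phi')>v_i(\phi-H_i).
\end{equation}

\begin{Proposition}\label{Simul}
Suppose that $\Phi$ is a finite subset of $M$. Then there are infinitely many $i$ such that $\ell_i(\phi)=0$ for all $\phi\in\Phi$.
\end{Proposition}

\begin{proof}
If $\phi$ is not near at $i$, then the norms of $\phi-H_i$ and $\phi-H_{i+1}$ have the same $\ord_i$. So $\ell_{i+1}(\phi)\le\ell_i(\phi)/m_i$ by (\ref{eqOrd}). Thus each single $\phi$ has $\ell_i(\phi)=0$ infinitely often. Further, if $\phi$ is near only finitely often, then $\ell_i(\phi)=0$ for $i\gg0$. So we may assume that every $\phi\in\Phi$ is near infinitely often.

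We next show that $\ell_i(H)=0$ for $i\gg0$ if $H\in K$. It suffices to show that $\ell_{i+1}(H)=0$ if $H$ is near at $i$. In this case $(H-H_{i+1})/\varrho_i\in R_i$. If it is a unit, then $\ord_{i+1}(H-H_{i+1})=0$. If not, it is divisible by $y_i$ in $R_{i+1}$, and $H$ is near at $i+1$.

Suppose that $\phi$ is near at some $j\ge i$. Then $\nu(\phi-H_j)\ge v_j(\phi-H_j)\ge\rho_j$, so by Lemma \ref{Frames},
\begin{equation}\label{eqNear}
\nu(\phi-H_i)\ge\min\{\rho_i,\ldots,\rho_j\}.
\end{equation}
Letting $i\to\infty$, we get $\nu(\phi-\phi')\ge\rho$ for all $\phi,\phi'\in\Phi$. We also observe that $v_i$ and $\nu$ agree on any given element of $M$ for $i\gg0$, as we see by taking its norm.

First suppose that $\nu(\phi-H)<\rho$ for all $\phi\in\Phi$ and $H\in K$. Then for large $i$,
$$
v_i(\phi-H_i)\le\nu(\phi-H_i)<\rho\le v_i(\phi-\phi').
$$
By (\ref{eqSame}), $\ell_i$ is constant on $\Phi$, and the proposition follows from the case of a single $\phi$.

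Otherwise there is $H\in K$ with $\nu(\phi-H)\ge\rho$ for all $\phi\in\Phi$. We claim that $H$ can be chosen so that, for infinitely many $i$, we have $\nu(\phi-H)\ge\rho_i$ for all $\phi\in\Phi$. This is clear if $\rho_i\le\rho$ infinitely often. If $\rho_i>\rho$ for all $i\ge i_0$, take $H=H_{i_0}$. Then $\nu(\phi-H)>\rho$ by (\ref{eqNear}), which proves the claim. For the large $i$ among those in the claim, $\ell_i(\phi)=\ell_i(H)=0$ by (\ref{eqSame}).
\end{proof}

\begin{Theorem}\label{Positive}
There are infinitely many $i$ such that $n_i(\tau)=0$ for all $\tau$ with $\lim r_i(\tau)>0$.
\end{Theorem}

\begin{proof}
Let $P\in T_i$. The homomorphism $\cP_0\to\cP_i$ induces a map of the open unit polydiscs about $P$. It is given by power series with integral coefficients. The determinant of its linear part has value $t_0+\cdots+t_{i-1}\le\epsilon$. Composing with the inverse of the linear part, we obtain the identity plus higher order terms whose coefficients have value at least $-\epsilon$. This composite is an automorphism of $B(P,s)$ if $s>\epsilon$.

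So for $s>\epsilon$, Lemma \ref{Frames} shows that the ball $B(P,s)$ for $\cP_i$ is, in the coordinates of $\cP_0$, the polydisc
\begin{equation}\label{eqLinear}
\val\xi_1\ge s+\nu(\kappa_i),\qquad\val(\xi_2-H\xi_1)\ge s+\nu(\kappa_i)+\rho_i.
\end{equation}
Here $H$ can be any element of $C$ with $\val(H-H_i(P))\ge\rho_i$.

Take the nonzero polynomials $g_j\in R_0[H]$ of Theorem \ref{ThmHL} for the lifted covers of all the $\tau$ in question. Let $\Phi$ be the set of their roots, and let $i$ be a large index as in Proposition \ref{Simul}. The leading coefficients of the $g_j$ have constant values on $T_i$. Choosing $H$ generically, we have for all $\phi\in\Phi$ that
$$
\val(H-\phi(P))=\min\{\rho_i,\ \val(\phi-H_i)(P)\}.
$$

The right hand side is independent of $P\in T_i$ and of the extension of $P$ to $M$. If $\phi$ is near at $i$, this is because $(\phi-H_i)/\varrho_i$ is integral over $R_i$. If not, then $(\phi-H_i)^{[M:K]}$ is a power of $x_i$ times an integral element whose norm is a unit.

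By Theorem \ref{ThmHL}, the splitting of $\cS$ over (\ref{eqLinear}) is independent of $P\in T_i$. Since $r_i>\epsilon$, the number $s_i(P_t)$ is independent of small $t>0$. So $n_i=0$ by (\ref{eqCrit}).
\end{proof}

\section{Slopes which tend to zero}\label{SecZero}

In this section we prove the following theorem.

\begin{Theorem}\label{Zero}
Suppose that $p\mid m_i$ for infinitely many $i$ and that $r_i(\tau)\to0$. Then $n_i(\tau)=0$ for $i\gg0$.
\end{Theorem}

\subsection{Reduction to characteristic $p$}
When the discriminant is small, the cover is determined by its reduction modulo $p$. This is the principle of close fields of Krasner and Deligne \cite{De}.

We first show that $\nu({\rm disc}\,S_i)\to0$. Let $x',y'$ be the coordinates of a presentation at $v_i$, and let $\sigma\ne1$ be in ${\rm Gal}(L_\tau/K)$. Suppose that $\sigma x'/x'-1$ and $\sigma y'-y'$ both have value at least $s>0$. Then two distinct points over the center of $B(P,s)$ lie in one polydisc which maps into $B(P,s)$. So $s\le r_i$. Thus for a suitable $c\in W$, the element $w=x'+cy'$ satisfies $v_i(\sigma w-w)\le r_i+\nu(x_i)$ for all $\sigma\ne1$. Hence $\nu({\rm disc}\,S_i)\le d^2(r_i+\nu(x_i))$, which tends to zero.

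Now (\ref{eqDisc}) gives $\nu(\Delta)\le\frac13$. So the discriminant of $\cS/p$ is a unit times a power of $x_0$ in $\cP_0/p$.

Let $C^\flat$ be the tilt of $C$. It is a complete algebraically closed field of characteristic $p$, with $\cO_{C^\flat}/p^\flat=\cO_C/p$. The rings $R_i^\flat=\cP_i/p=k[x_i,y_i]^h$ are related by the quadratic transforms (\ref{eqStep}). Define $v_i^\flat$, $\nu^\flat$, $T_i^\flat$ and $s_i^\flat$ as before, using $\cS/p$ and $C^\flat$, and normalizing so that $x_i$ has the value $\nu(x_i)$.

Let $t$ be small and irrational. Lift the reduction modulo $p$ of $P_t$ to a point $P_t^\flat\in T_i^\flat$. Its valuation is monomial, because $t$ is irrational. By (H1), the splitting over a ball is decided modulo $p$, so
\begin{equation}\label{eqTilt}
s_i^\flat(P_t^\flat)=s_i(P_t)=r_i-n_it.
\end{equation}
As in (\ref{eqMax}), it follows that $s_i^\flat\le r_i$ on $T_i^\flat$.

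For the rest of the section we work in characteristic $p$, and we omit the symbol $\flat$. We write $B_i(Q,s)$ for the balls of $R_i$. Let $Q+h$ be the point obtained from $Q$ by the translation $(x_0,y_0)\mapsto(x_0,y_0+h)$.

\subsection{Translations}

\begin{Lemma}\label{Translate}
There are numbers $0<\delta_1<\delta_2<\cdots$ such that the following hold for $Q\in T_i$.
\begin{enumerate}
\item[1)] If $\val h>\delta_i$, then $Q+h\in T_i$, and translation by $h$ maps $B_i(Q,s)$ isomorphically onto $B_i(Q+h,s)$ for all $s>0$.
\item[2)] If $\val h\ge\delta_i+s$, then $Q+h\in B_i(Q,s)$.
\item[3)] For $\val h>\delta_i$, the value of $y_i(Q+h)$ runs through all small positive real numbers.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the Berkovich line over $k((x_0))$ with coordinate $y_0$. The valuations centered at $z_i$ form a connected component of the complement of $v_i$. After extension of scalars to $C$ by $Q$, this component becomes a union of conjugate open discs whose boundary points lie over $v_i$. Let $\val h>\delta_i$ be the disc containing $Q$. The closure of the component for $i+1$ lies in the component for $i$, so $\delta_i<\delta_{i+1}$. The function $y_i(Q+h)$ has positive value on the disc, and $v_i(y_i)=0$. This gives 3).

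Let $\partial_m$ be the Hasse derivatives with respect to $y_0$. Since $v_i$ is induced by the Gauss valuation of the disc,
$$
v_i(\partial_mg)+m\delta_i\ge v_i(g)
$$
for $g\in k[x_0,y_0]$. This inequality passes to $k(x_0,y_0)$, because the Taylor expansion is a ring homomorphism. Apply it to $x_i$ and $y_i$. Their derivatives are in $R_i[1/x_i]$, so $\partial_mx_i/x_i$ and $\partial_my_i$ have value at least $-m\delta_i$ everywhere on $T_i$. This gives 2).

It also shows that for $\val h>\delta_i$, the translations by $h$ and $-h$ are inverse automorphisms of the open unit polydisc $\cup_sB_i(Q,s)$. Such automorphisms are given by integral power series, so they are isometries. This gives 1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Zero}]
Let $Q$ be a point inducing $\nu$, and let $\delta=\lim\delta_i\le\infty$. Let $\lambda$ be the infimum of the $s>0$ such that the cover splits over the disc $\{Q+h\mid\val h\ge s\}$. It is rational by Theorem \ref{ThmHL}.

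If $\val h\ge\delta$, then $Q+h\in T_i$ for all $i$. Since $s_i\le r_i\to0$, part 2) of Lemma \ref{Translate} shows that the cover splits over the disc $\{Q+h+h'\mid\val h'\ge s\}$ for every $s>\delta$. In particular $\lambda\le\delta$. If $\lambda=\delta$, set $\mu=\delta$. Otherwise choose a rational number $\mu$ with $\lambda<\mu<\delta$. In both cases, the cover of the closed disc $\val h\ge\mu$ splits over every residue disc.

We regard this cover over the completed algebraic closure of the field of $\nu$, whose residue field is $k$. Its canonical reduction has degree $d$ over ${\mathbb A}^1_k$, and it has $d$ points in every fiber. So the reduction is a finite \'etale cover $Z$ of ${\mathbb A}^1_k$. By uniqueness of \'etale liftings, our cover is the pullback of $Z$ by $w=h/\pi$, where $\pi$ has value $\mu$. A different choice of $\pi$ only changes $Z$ by a scaling of $w$ by an element of $k^\times$.

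By Hensel's lemma, there is a constant $e\ge0$ such that $Z$ splits over every disc
\begin{equation}\label{eqZ}
\val(w-w_0)>e\max\{0,-\val w_0\}.
\end{equation}
Choose $N$ with $p^N\ge e+1$. Since $p$ divides infinitely many $m_i$, we can take $\pi=x_j^{c}$ for some $j$ and some $c\in p^N\ZZ_{(p)}$. Then on a ball $B_i(Q',s)$ with $i\ge j$, a branch of $\pi$ is defined, and
\begin{equation}\label{eqPi}
\val(\pi/\pi(Q')-1)\ge p^Ns.
\end{equation}

We now let the center $b$ vary near $\nu$. An isomorphism between the cover at $b+w\pi(b)$ and $Z$ at $w$ is determined by its restriction to $w=0$. So the isomorphism which we have at $\nu$ is defined over the extension obtained by adjoining $\pi$ to the Galois closure of the cover. By (H2), it extends over this extension to all $b$ near $\nu$ and all $w$ with $\val w>-\gamma$, for some $\gamma>0$. Take $i\ge j$ so large that this applies to all $b\in T_i$, and $\delta_i>\mu-\gamma$.

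Suppose that $Q'\in T_i$, that the cover splits over $B=B_i(Q',s)$, and that $\val h>\delta_i$. We will show that the cover splits over $B+h$. The ball $B$ lifts to the above extension. So the cover of $B+h$ is the pullback of $Z$ by the function $w=h/\pi$ on $B$. We may assume that $Z$ is not split.

Then the cover does not split over $\{Q'+h'\mid\val h'\ge\mu\}$. By 2) of Lemma \ref{Translate}, $\delta_i+s>\mu$. Thus $w_0=h/\pi(Q')$ has value larger than $-s$. By (\ref{eqPi}), on $B$ we have that
$$
\val(w-w_0)>(p^N-1)s\ge es.
$$
So the cover splits over $B+h$, by (\ref{eqZ}).

By symmetry and 1) of Lemma \ref{Translate}, $s_i(Q'+h)=s_i(Q')$ whenever $\val h>\delta_i$. By 3) of that lemma, the points $Q'+h$ induce the monomial valuation of $P_t$ for every small irrational $t$. The number $s_i$ only depends on the valuation, by (\ref{eqTaylor}). So (\ref{eqTilt}) is independent of $t$, and $n_i=0$.
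\end{proof}

\section{Existence of clean models}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $E$ be a vertical component of $D$. At all but finitely many points $z$ of $E$, the local monodromy group is the inertia group of $E$. There are finitely many refined Swan conductors along $E$, and they have order zero at almost all points. Horizontal components contain only finitely many points of the special fiber. So $\cF$ is clean outside of a finite set, and this remains true after blowing up.

Suppose that the process does not stop. By K\"onig's lemma, there is an infinite sequence of points as in Section \ref{SecSeq}, at none of which $\cF$ is clean. By Propositions \ref{CaseFree} and \ref{CaseCross}, it contains infinitely many free points and infinitely many crossings. By Corollary \ref{Finite}, $\sum t_i<\infty$. By Proposition \ref{Tame}, $p$ divides infinitely many $m_i$.

For each $\tau$, the numbers $r_i(\tau)$ are nonincreasing by Proposition \ref{Ineq}, so they have a limit. By Theorems \ref{Positive} and \ref{Zero}, there is an $i$ such that $n_i(\tau)=0$ for all $\tau$. Then $\cF$ is clean at $z_i$, a contradiction.
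\end{proof}

\begin{proof}[Proof of Corollary \ref{Global}]
Cleanliness at a closed point of residue characteristic $p$ is tested after base change to $W(\overline{\mathbb F}_p)$. This base change commutes with blowing up the non clean points. For all but finitely many $p$, the divisor $D$ has no vertical component over $p$. The local monodromy groups over such a $p$ have order prime to $p$, by Abhyankar's lemma, so $\cF$ is clean there. Apply Theorem \ref{Main} at the remaining primes.
\end{proof}

\section{Appendix}

In this appendix we prove the two lemmas of Section \ref{SecRank1}. The second is a form of a well known approximation argument (\cite{Kap}, \cite[Section 6.3]{GR}).

\begin{proof}[Proof of Lemma \ref{Unique}]
Realize $M/K$ by a Galois cover of Berkovich curves near $\nu$. The unique point $\nu_M$ over $\nu$ is of type 1 or 4. By semistable reduction, it has a basis of neighborhoods which are virtual open discs. Intersecting the translates of a small one, we get such a disc which is stable under ${\rm Gal}(M/K)$.

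This finite group fixes $\nu_M$ and the boundary point of the disc. So it fixes the segment between them pointwise. The image of this segment is a segment ending at $\nu$. The $v_i$ converge to $\nu$ along a segment, and any two segments ending at $\nu$ agree near $\nu$. Thus for $i\gg0$ there is a fixed point over $v_i$, so the extension of $v_i$ is unique.

For large $i$, $M$ is unramified over $R_i[1/x_i]$. The fixed field of the inertia group of $v_i$ is then unramified over $R_i$ in codimension one. It is the trivial extension, by purity of the branch locus.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Order}]
The group ${\rm Gal}(M/K)$ is solvable. We first consider a cyclic step $M_1/M_0$ of prime degree $l$. All residue fields are $k$, and all value groups are dense in $\RR$.

If the value group grows, take $w$ of small positive value not in $\nu M_0$. The values of $1,w,\ldots,w^{l-1}$ are distinct modulo $\nu M_0$. So $b\cO_{M_1}\subset\cO_{M_0}[w]$ if $\nu(b)\ge l\nu(w)$.

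Otherwise the extension is immediate and $l=p$. For a generator $w$, the set $\nu(w-M_0)$ has no largest element. Its supremum $\beta$ is at most $\nu(\sigma w-w)$ for every automorphism $\sigma$. Replacing $w$ by $(w-c)/c'$ with $c,c'\in M_0$, we may assume that $\nu(w)=0$ and that $\beta$ is as small as we like.

Suppose that $\gamma$ has degree less than $p$ over $M_0$. Then $\nu(w-\gamma)<\beta$. For otherwise all conjugates $\gamma'$ of $\gamma$ would satisfy $\nu(w-\gamma')\ge\beta$, and so would their average, which is in $M_0$. Factor a polynomial $g$ over $M_0$ of degree less than $p$ into linear factors. We see that $\nu(g(w))$ exceeds the least value of the coefficients of $g$ by at most $p\beta$. So $b\cO_{M_1}\subset\cO_{M_0}[w]$ if $\nu(b)\ge p\beta$.

Now go up a tower of such steps. Multiply each new generator by an element of $K$ of small value, so that its minimal polynomial has coefficients in the order already constructed. The resulting order has the required properties.
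\end{proof}

\end{document}
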